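\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\A{{\mathbb A}}
\def\HH{{\mathbb H}}
\def\OO{{\mathcal O}}
\def\U{{\mathcal U}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\diag{\operatorname{diag}}
\def\SL{\mathrm{SL}(2,\C)}
\def\PSL{\mathrm{PSL}(2,\C)}
\def\SU{\mathrm{SU}(2)}

\begin{document}
\title[Constant mean curvature and prescribed holonomy]{Constant mean
curvature surfaces with prescribed holonomy in space-forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

The Gauss-Codazzi equations for a surface of constant mean curvature $c$ in
a 3-manifold of constant curvature $k$ involve these two numbers only through
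$\lambda=k+c^2$. A solution on a closed surface determines an immersion of
the universal cover into a simply connected space-form. This immersion is
equivariant under a representation of the fundamental group, its holonomy.
The surface closes up in a given complete 3-manifold when the holonomy lies
in the deck group. The global existence problem is therefore to decide which
representations occur. We treat this problem for $\lambda>0$ and genus at
least two.

For $\lambda<0$ the solutions were parameterized by Gon\c{c}alves and
Uhlenbeck \cite{G-U}, in work completed by Huang, Lucia and Tarantello
\cite{H-L-T}. For $\lambda=0$ see \cite{T-T}. As is pointed out in
\cite{G-U}, the convexity behind that theory is lost when $\lambda>0$. In
this range tori are described by spectral curves \cite{P-S,Hi,Bo}. Surfaces
of higher genus have been built by reflection \cite{La}, by gluing \cite{Ka}
and by loop group methods \cite{Tr,H-H-T}. In a general closed 3-manifold,
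min-max theory gives a surface for each $c$ with no control of the topology
\cite{Z-Z}. Gaia and Li \cite{G-L} obtain, for almost every $c$, a branched
surface whose genus is at most the Heegaard genus. A homotopy class can be
prescribed for incompressible minimal surfaces \cite{S-Y,S-U}, but that
depends on minimization. We know of no comparable result for $\lambda>0$.

We prove that \emph{for every $c>1$, every non-elementary representation of a
closed surface group in $\SL$ is the holonomy of infinitely many immersions
into $\HH^3$ with constant mean curvature $c$}. The immersions have no branch
points. So in a complete oriented hyperbolic 3-manifold, every non-elementary
homotopy class of surfaces of any genus $g\ge2$ contains infinitely many
immersions of each constant mean curvature $c>1$. This fails for every
$c<1$. The same proof works in $\R^3$ for all $c\ne0$, and in $S^3$ for all
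$c$, minimal surfaces included. There it realizes an explicit open dense set
of representations. The precise statement is Theorem \ref{thm:main}. We do
not treat reducible holonomy or the value $\lambda=0$, and we make no claim of
embeddedness.

The model for the result is the theorem of Gallo, Kapovich and Marden
\cite{G-K-M} on projective structures, and we begin with their pants
decomposition. (Lin and Markovic \cite{L-M} have a theorem of this kind for
holomorphic systems.) We pinch the curves of the decomposition and put a very
long cylinder of finite spectral genus in each neck. The loop group
construction is that of \cite{D-P-W}, carried out on a small circle as in
\cite{D-H}. Opening nodes in this setting is due to Traizet \cite{Tr}, and
the unitarization of pairs of pants appears in \cite{S-K-K-R}. The form
$\delta\nu\,dq-\delta q\,d\nu$ in our linear analysis comes from the theory
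of period preserving deformations \cite{G-S}. Opening double points of a
spectral curve to gain nondegeneracy goes back to \cite{E-K-T}, and
approximation by finite gap data to \cite{M-O}.

The difficulty is that the trace along a neck must stay in a small real
interval when the spectral parameter is on the unit circle, and yet take an
arbitrary value at one point inside. Delaunay necks cannot do this. We show
that necks of high spectral genus can, that they may be chosen nondegenerate,
and that the whole period problem then decouples into one problem for each
neck.

\section{The loop group formulation}

Let $S$ be a closed oriented surface of genus $g\ge2$, and put
$\Gamma=\pi_1(S)$ and $n=3g-3$. For $k=-1,0,1$ we realize the space-form $N$
as the positive Hermitian matrices of determinant one, as
$\mathfrak{su}(2)$, or as $\SU$, with base point $o=I$, $0$, $I$. The
universal cover of its group of orientation preserving isometries is
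$$G=\SL,\qquad \SU\ltimes\mathfrak{su}(2),\qquad \SU\times\SU\ .$$
The holonomy of an equivariant immersion always lifts to $G$, since the
obstruction is $w_2(TS\oplus\R)=0$. We assume $\lambda>0$, and we choose the
normal so that $c\ge0$. The construction uses four ingredients.

1.
The spectral parameter is $\zeta=e^{i\theta}\in\C^*$, and a prime denotes
$d/d\theta=i\zeta\,d/d\zeta$. A function of $\zeta$ is \emph{symmetric} if it
is real on the unit circle $S^1$. Define a divisor $Z$ of degree two by
$$
\begin{array}{lll}
k=-1:& Z=\{\zeta_0,1/\zeta_0\},\quad 0<\zeta_0<1,\quad
& c=(1+\zeta_0^2)/(1-\zeta_0^2),\\
k=0:& Z=\{1,1\},& c=2,\\
k=1:& Z=\{e^{i\phi},e^{-i\phi}\},& c=\cot\phi\ .
\end{array}
$$
When $k=0$ the other values of $c$ are reached by scaling. Let $\omega$ be a
symmetric Laurent polynomial of degree one with zero divisor $Z$. If
$F(\zeta)\in\SL$ is holomorphic, and unitary on $S^1$, we write $F|_Z\in G$
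for
$$F(\zeta_0),\qquad (F,F'F^{-1})(1),\qquad (F(e^{i\phi}),F(e^{-i\phi}))\ .$$
This is multiplicative in $F$. If $F$ is given only up to sign and $k=1$, we
lift it continuously over the arc $|\theta|\le\phi$. For a function $f$ we
write $f|_Z\in\R^2$ for $f(\zeta_0)$, for $\Re(f(1),f'(1))$, or for
$\Re(f(e^{i\phi}),f(e^{-i\phi}))$.

2.
Suppose such an $F$ also depends on a point of a Riemann surface, and
\begin{equation}\label{frame}
F^{-1}dF=\zeta^{-1}\Phi+A-\zeta\Phi^*,
\end{equation}
where $\Phi$ is a nilpotent $(1,0)$ form without zeros. Then $F|_Z\cdot o$ is
a conformal immersion of mean curvature $c$. This is the Sym-Bobenko formula
\cite{Bo}. To check it, choose a unitary gauge in which $\Phi$ is strictly
upper triangular. Flatness makes $A^{0,1}$ upper triangular. In the moving
frame, and up to a common factor $-i$ when $k\ge0$, the differential of the
map is $a(\Phi+\Phi^*)$ and its normal is $n_0=\diag(1,-1)$. The differential
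of the normal is $-b(\Phi+\Phi^*)+[A,n_0]$. Here $(a,b)$ is
$(\zeta_0^{-1}-\zeta_0,\zeta_0^{-1}+\zeta_0)$, $(1,2)$ or
$(2\sin\phi,2\cos\phi)$. The term $[A,n_0]$ is the trace-free part of the
shape operator, so the mean curvature is $b/a=c$.

3.
Cut $S$ into pairs of pants $Y$ along curves $\gamma_1,\dots,\gamma_n$.
Represent each $Y$ by a sphere with three punctures. At each puncture fix a
M\"obius coordinate, so that the closed unit discs are disjoint. Let $z,\hat z$
be the two coordinates belonging to $\gamma_j$. The identifications
$$z\hat z=t_j=e^{h_j},\qquad \log z+\log\hat z=h_j$$
define, for small $t\in(\C^*)^n$, a marked Riemann surface $X_h$. The family
extends to a nodal curve at $t=0$. Its quadratic differentials form a
holomorphic vector bundle of rank $n$ near $t=0$. In the $j$-th neck a
section has the form $\varphi\,(dz/z)^2$, with $\varphi$ holomorphic in
$z,\hat z$ and the remaining $t$'s. Choose a frame $Q_1,\dots,Q_n$ such that
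at $t=0$ the coefficient $\varphi$ of $Q_j$ is $1$ at the $j$-th node and $0$
at the others. All transition maps of $X_h$ are M\"obius. So for $P\in\C^n$
the ratio of two solutions of
\begin{equation}\label{ode}
\psi_{zz}=Q\psi,\qquad Q\,dz^2=\tfrac14\sum_j(P_j-1)Q_j,
\end{equation}
develops a projective structure on $X_h$. We call it the structure $(h,P)$.

4.
Suppose we have a representation of each $\pi_1(Y)$ in $\SL$. Suppose also
that for each side of each $\gamma_j$ we have a M\"obius coordinate on
$\mathbb P^1$, say $\mu$ or $\hat\mu$, in which the oriented boundary loop
acts as multiplication by $s_j^2$. For $T\in(\C^*)^n$ the identifications
$\mu\hat\mu=T_j$ then give a representation of $\Gamma$ in $\PSL$. We
normalize it to agree with the given one on a fixed pair of pants, and say
that it is \emph{glued with parameters} $T_j$.

\medskip
Fix $0<\epsilon<1$, with $\epsilon<\zeta_0$ if $k=-1$, and put
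$$D=\{|\zeta|\le\epsilon\},\qquad C=\{|\zeta|=\epsilon\},\qquad
\A=\{\epsilon\le|\zeta|\le1\}\ .$$
We use the Iwasawa decomposition in the form proved by McIntosh \cite{Mc}.
Every smooth loop $C\to\SL$ is a product $FB$. Here $F$ extends
holomorphically to $\epsilon<|\zeta|<1/\epsilon$ and is unitary on $S^1$, and
$B$ extends holomorphically to $|\zeta|<\epsilon$. The factors are unique up
to a constant unitary matrix, and can be chosen to depend smoothly on the
loop. The same holds in $\PSL$, because the non-contractible loop
$\diag(\zeta^{1/2},\zeta^{-1/2})$ is unitary.

\begin{prop}\label{prop:dpw}
Let $h(\zeta)$ and $\zeta P(\zeta)$ be holomorphic near $D$, with
$e^{h(\zeta)}$ small. Let $\rho_\zeta:\Gamma\to\PSL$ be holomorphic near $\A$
and unitary on $S^1$. Suppose that for $\zeta$ near $C$ the structure
$(h(\zeta),P(\zeta))$ has a $\rho_\zeta$-equivariant developing map which is
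holomorphic in $\zeta$. Then the universal cover of $X_{h(0)}$ has a conformal
immersion in $N$ with mean curvature $c$ and holonomy $\rho_\zeta|_Z$.
\end{prop}

\begin{proof}
Each point $x_0\in\tilde X_{h(0)}$ has a neighborhood $U$ with embeddings
$U\to\tilde X_{h(\zeta)}$ which are M\"obius in the coordinate $z$,
holomorphic in $\zeta\in D$, and the identity at $\zeta=0$. Outside the necks
we take $z\mapsto z$. In the $j$-th neck we add $a(h_j(\zeta)-h_j(0))$ to
$\log z$, where $a=\log|z(x_0)|/\Re h_j(0)$. Pull \eqref{ode} back to $U$. For
$\zeta\in C$ let $\psi$ be the $\C^2$-valued solution, defined up to a
constant factor, which gives the developing map. Put
$\Psi=(\psi,\zeta\psi_z)\in\mathrm{PGL}(2,\C)=\PSL$. Then
\begin{equation}\label{potential}
\Psi^{-1}d\Psi=\begin{pmatrix}0&\zeta Q\\ \zeta^{-1}&0\end{pmatrix}dz,
\end{equation}
and $\zeta Q$ is holomorphic on $D$.

Compare two such loops $\Psi_1,\Psi_2$ at the same point $x$. The quotient
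$\Psi_1^{-1}\Psi_2$ does not depend on the choice of developing map, so it is
holomorphic on $D\setminus0$. Near $\zeta=0$ it is a product of two factors.
One is transport by \eqref{potential} along a segment whose length is
$O(\zeta)$. The other comes from the change of coordinate, and has the form
$\left(\begin{smallmatrix}a&\zeta b\\0&1/a\end{smallmatrix}\right)$. Both are
holomorphic and invertible at $\zeta=0$.

Hence the unitary factor in $\Psi=FB$ is defined on $\tilde X_{h(0)}$, up to
right multiplication by unitary matrices independent of $\zeta$. With the
same ambiguity, $F(\gamma x)=\rho_\zeta(\gamma)F(x)$. The form
$F^{-1}dF=B\Psi^{-1}d\Psi B^{-1}-dB\,B^{-1}$ has a simple pole at $\zeta=0$,
whose residue is nilpotent, of type $(1,0)$ and nowhere zero. Reflection in
$S^1$ gives \eqref{frame}.
\end{proof}

The holonomy of $(h,P)$ is easy to describe when $t$ is small.

\begin{lem}\label{lem:neck}
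Let $P_j=\nu_j^2$, with $\nu$ near a compact subset of $(\C\setminus\Z)^n$.
For small $t$, the holonomy of $(h,P)$ is glued with parameters
$e^{\tilde\nu_jh_j}$ from representations $\varrho_Y$ and coordinates
$\mu,\hat\mu$. The trace of $\varrho_Y$ on $\gamma_j$ is
$-2\cos\pi\tilde\nu_j$, and $s_j=-e^{\pi i\tilde\nu_j}$. The data
$\tilde\nu,\varrho_Y,\mu,\hat\mu$ are holomorphic in $(\nu,t)$, also at
$t=0$, and $\tilde\nu=\nu+O(|t|)$. Changing the sign of $\nu_j$ changes the
sign of $\tilde\nu_j$, inverts the two coordinates at $\gamma_j$, and changes
nothing else.
\end{lem}

\begin{proof}
In the $j$-th neck, $d/d\log z$ is the operator
$\partial=z\partial_z-\hat z\partial_{\hat z}$. The function
$z^{1/2}\exp\int r\,d\log z$ solves \eqref{ode} when
$\partial r+r^2=z^2Q+\frac14$. The right side is holomorphic in $z,\hat z$ and
the remaining $t$'s, and equals $\nu_j^2/4$ at the origin. Work in the Banach
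algebra of power series which converge absolutely on $|z|,|\hat z|\le\delta$.
Since $\nu_j\notin\Z$, the operators $\partial\pm\nu_j$ have inverses bounded
independently of $\delta$. For small $\delta$ and $t$, the contraction
principle gives solutions $r_\pm$ close to $\pm\nu_j/2$.

Write $r_+-r_-=\tilde\nu_j+\partial m$, where $\tilde\nu_j$ collects the
powers of $z\hat z=t_j$ and $m$ has no such terms. Then
$$\mu=z^{\tilde\nu_j}e^m,\qquad\hat\mu=\hat z^{\tilde\nu_j}e^{-m}$$
are developing maps, and $\mu\hat\mu=e^{\tilde\nu_jh_j}$. Let $\varrho_Y$ be
the monodromy of \eqref{ode} on $Y$, for a basis of solutions normalized at a
base point. Its eigenvalues on $\gamma_j$ are $-e^{\pm\pi i\tilde\nu_j}$. We
express $\mu$ and $\hat\mu$ in these bases by evaluating at $z=\delta/2$ and
at $\hat z=\delta/2$. Only fixed compact parts of the pants are involved, so
everything is holomorphic at $t=0$. Changing the sign of $\nu_j$ exchanges
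$r_+$ and $r_-$.
\end{proof}

We also need a scalar Riemann-Hilbert problem. For $K=D,C,\A,S^1$, let
$\OO(K)$ be the Banach algebra of bounded holomorphic functions on the open
set obtained by enlarging $K$ by a fixed small amount in $\log|\zeta|$. Near
$S^1$ we write $\Im f$ for the symmetric function
$(f(\zeta)-\overline{f(1/\bar\zeta)})/2i$.

\begin{lem}\label{lem:rh}
Let $a\in\OO(C)$ be invertible, with winding number $-m$. The operator
$(f,f_0)\mapsto(f-af_0,\Im f)$, from $\OO(\A)\times\OO(D)$ to the product of
$\OO(C)$ and the symmetric part of $\OO(S^1)$, is Fredholm of real index
$2m+1$. If $m\ge0$ it is onto. The functions $f$ in its kernel are then the
symmetric Laurent polynomials of degree at most $m$, multiplied by a fixed
symmetric function without zeros on $\A$.
\end{lem}

\begin{proof}
By Laurent expansion, $\log(\zeta^ma)$ is the sum of a symmetric element of
$\OO(\A)$ and an element of $\OO(D)$. This reduces us to $a=\zeta^{-m}$. For
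$f=\sum c_l\zeta^l$ the operator then prescribes $c_l$ for $l<-m$, and
$c_l-\bar c_{-l}$ for all $l$. The assertions follow.
\end{proof}

\section{Solutions for $\lambda>0$}

Call $\rho:\Gamma\to G$ \emph{admissible} if $S$ has a pants decomposition
with two properties.
\begin{itemize}
\item[(i)] $\rho$ is irreducible on each pair of pants. For $k=0$ this refers
to the $\SU$ part, and for $k=1$ to both factors.
\item[(ii)] If $k\le0$, each $\rho(\gamma_j)$ has positive translation length
in $N$.
\end{itemize}
For $k=-1$, every non-elementary representation in $\SL$ is admissible.
Indeed there is a decomposition in which each pair of pants is mapped
isomorphically onto a Schottky group \cite{G-K-M,LF}. (The exceptions found by
Le Fils \cite{LF} do not lift to $\SL$.) For $k=0,1$, the conditions for any
one decomposition already hold on an open dense set of full measure.

\begin{thm}\label{thm:main}
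If $\lambda=k+c^2>0$, every admissible representation $\rho:\Gamma\to G$ is
the holonomy of an immersion $\tilde S\to N$ of constant mean curvature $c$.
There is a sequence of such immersions whose conformal structures leave every
compact subset of moduli space. In particular this holds for $N=\HH^3$, every
$c>1$ and every non-elementary $\rho:\Gamma\to\SL$.
\end{thm}

We first describe the data to be placed in a neck. A \emph{trace function} is
a symmetric holomorphic function $\Delta$ on $\C^*$, with $|\Delta|<2$ on
$S^1$, such that near $\zeta=0$
$$\Delta=-2\cos\pi\nu,\qquad P=\nu^2\ \text{ is meromorphic with a simple
pole.}$$
Only finitely many zeros of $4-\Delta^2$ have odd order. So
$y=\sqrt{4-\Delta^2}=2\sin\pi\nu$ defines a compact double cover $\Sigma$ of
the sphere, branched at these zeros and at $0,\infty$. The words odd and even
will refer to the exchange of sheets. The differential $d\nu=d\Delta/\pi y$ is
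odd, has real periods, and its only poles are double poles over $0$ and
$\infty$.

Let $\Sigma_+$ be the part of $\Sigma$ over the unit disc. For each
$w_0\in\C$ there is a unique harmonic function on $\Sigma_+$ which vanishes
on the boundary and has the singularity $\Im(w_0\nu)$ over $0$. It is odd. We
write it as $\Im q$, where near $\zeta=0$
$$q=\nu w,\qquad w\ \text{holomorphic},\qquad w(0)=w_0\ .$$
By reflection $dq$ is a meromorphic differential on $\Sigma$. The multivalued
function $q$ is real over $S^1$ and at the branch points in $\C^*$. We call
the pair $(\Delta,q)$ \emph{regular} for the radius $\epsilon$ if the
following conditions hold.
\begin{itemize}
\item[(R1)] $P$ and $P'$ are holomorphic and without zeros on $D\setminus0$,
$\Im w>0$ on $D$, and $\Delta\ne\pm2$ on $C$.
\item[(R2)] The zeros of $4-\Delta^2$ and of $\Delta'$ in $\A$ are simple.
\item[(R3)] If $\beta$ runs over the zeros of $\Delta'$ in
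$\epsilon\le|\zeta|\le1/\epsilon$, then
$$q'(\beta)\ne0\ \text{ for all }\beta,\qquad
\sum_\beta\frac1{\nu''(\beta)\,q'(\beta)}\ne0\ .$$
\end{itemize}

Fix a decomposition satisfying (i) and (ii). Let $\tau_j\in\R^2$ be the trace
of $\rho(\gamma_j)$. It is a complex number, the 1-jet of a real function, or
a pair of real numbers, according to the value of $k$. For a vector of traces
$\xi\in\C^n$ and a pair of pants $Y$ with boundary curves
$\gamma_a,\gamma_b,\gamma_d$, put
$$\kappa_Y(\xi)=\xi_a^2+\xi_b^2+\xi_d^2-\xi_a\xi_b\xi_d-4\ .$$
A representation of $\pi_1(Y)$ with these traces is irreducible exactly when
$\kappa_Y\ne0$, and it is then unique up to a unique conjugation in $\PSL$.
Let $\U$ be the set of $\xi\in(-2,2)^n$ with all $\kappa_Y<0$. These are the
traces of irreducible unitary representations of the pants. The set $\U$ is
open, contains $0$, and is convex. Indeed the condition on $Y$ says that the
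symmetric $3\times3$ matrix with diagonal entries $2$ and other entries
$\xi_a,\xi_b,\xi_d$ is positive definite.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Theorem \ref{thm:data} below gives a radius $\epsilon$ and regular pairs
$(\Delta^0_j,q^0_j)$, $j=1,\dots,n$, such that
\begin{equation}\label{data}
\begin{split}
&\Delta^0_j|_Z=\tau_j,\qquad\Delta^0(S^1)\subset\U,\qquad
\kappa_Y(\Delta^0)\ne0\ \text{ on }C,\\
&\text{no two of the functions $4-(\Delta^0_j)^2$ have a common zero in }\A\ .
\end{split}
\end{equation}
Adding a real multiple of $\nu_j$ to $q_j^0$ preserves regularity. By (ii),
$\Im\nu_j(\zeta_0)\ne0$ if $k=-1$, and $\nu_j'(1)\ne0$ if $k=0$. So we may
assume that
\begin{equation}\label{normalize}
q^0_j(\zeta_0)\in\R\ \text{ if }k=-1,\qquad (q^0_j)'(1)=0\ \text{ if }k=0\ .
\end{equation}
We will perturb these data until Proposition \ref{prop:dpw} applies with
$h_j=iLw_j$, where $L$ is a large real number.

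\medskip
\emph{Step 1. Representations over $\A$.}
Let $W$ be the set of $(\zeta,\xi)$ with $\zeta$ in an open annulus slightly
larger than $\A$ and $|\xi-\Delta^0(\zeta)|<\delta$. For small $\delta$ there
are representations $\sigma_Y(\zeta,\xi):\pi_1(Y)\to\SL$, holomorphic on $W$,
with boundary traces $\xi$. To see this, note that by \eqref{data} one
boundary trace of $Y$ is locally different from $\pm2$, say $\xi_d=s+1/s$. The
matrices
$$\begin{pmatrix}\xi_a&-1\\1&0\end{pmatrix},\qquad
\begin{pmatrix}0&s\\-1/s&\xi_b\end{pmatrix}$$
then give a local family. Cover $\A$ by small discs so that the finitely many
zeros of $\kappa_Y(\Delta^0)$ stay away from the overlaps. The local families
differ by a holomorphic cocycle with values in $\PSL$. Since $W$ is Stein and
homotopy equivalent to a circle, the cocycle is trivial by the Oka-Grauert
principle \cite{Fo}.

The matrix $M$ of a boundary loop $\gamma_j$ is never $\pm I$, because its
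trace $\xi_j$ has no critical point on $W$. Its eigenlines therefore form a
line bundle on the double cover $s+1/s=\xi_j$ of $W$. This cover is Stein and,
by (R2), has the homotopy type of an open Riemann surface. So there is a
holomorphic eigenvector $e$ without zeros. Let $e^\dagger$ be its value on the
other sheet. Where $\xi_j\ne\pm2$, define a coordinate by
$\mu(ae+be^\dagger)=a/b$, and define $\hat\mu$ in the same way on the other
side of $\gamma_j$.

Now let $\Delta\in\OO(\A)^n$ be close to $\Delta^0$. Put $\xi=\Delta(\zeta)$
and $s_j=(\Delta_j-iy_j)/2$. Suppose $T_j$ is a holomorphic function without
zeros on the cover of $\A$ defined by $y_j$, such that
\begin{equation}\label{T}
T_jT_j^\dagger=1,\qquad T_j=1\ \text{ at the branch points.}
\end{equation}
Gluing the $\sigma_Y$ with parameters $T_j$ gives representations $\rho_\zeta$
which do not depend on the choice of sheets. They are also holomorphic at the
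branch points. Indeed, let $u$ be an odd local coordinate there, and write
$e=e_0+ue_1$ with $e_0,e_1$ even. Differentiating $Me=se$ at $u=0$ shows that
$(M-s)e_1$ is a nonzero multiple of $e_0$, so $e_0,e_1$ is a basis. Write
$T_j=e^{2\chi}$ with $\chi$ odd. In such bases on the two sides the
identification is
$$\begin{pmatrix}\cosh\chi&-u^{-1}\sinh\chi\\
u\sinh\chi&-\cosh\chi\end{pmatrix},$$
which is even, holomorphic and invertible.

\medskip
\emph{Step 2. The conditions on $T_j$.}
Suppose $\zeta\in S^1$ and $\xi\in\U$. Then $\sigma_Y$ fixes a single point of
$\HH^3$. It lies on the axis of $\gamma_j$, at some height $d$ in the upper
half-space with boundary coordinate $\mu$. The glued representation fixes a
point if $|T_j|=d\hat d$ for every $j$. It suffices to ask this on the sheet
$y_j>0$. The function $m_j=\log(d\hat d)$ is real analytic in $(\zeta,\xi)$,
and we extend it holomorphically.

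Next let $\zeta$ be near $C$, let $P$ be close to $P^0(\zeta)$, and let $t$ be
small. The representation $\varrho_Y$ of Lemma \ref{lem:neck} is conjugate to
$\sigma_Y(\zeta,-2\cos\pi\tilde\nu)$ by a unique element of $\PSL$. Under this
conjugation the coordinates of Step 1 are multiples of those of the lemma. So
the two glued representations agree if $T_j=K_je^{\tilde\nu_jh_j}$, for
certain holomorphic functions $K_j(\zeta,\nu,t)$ without zeros. The function
$K_j$ is inverted when $\nu_j$ changes sign, and is even in the other
$\nu$'s. The double cover of $C$ defined by $\nu_j$ is a circle, on which the
exchange of sheets is a half turn. Hence $K_j$ has winding number zero there,
and $K_j=\pm e^{\ell_j}$ with $\ell_j$ holomorphic, bounded and odd. With this
same sign we put
$$T_j=\pm e^{iLq_j}\ .$$

We specify the class of functions $q_j$, dropping the index. Let
$z_1,\dots,z_p$ be the zeros of $4-\Delta^2$ in $\A$. Join them to $C$ by
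disjoint arcs. An odd holomorphic form on the cover has a unique odd primitive
$q$ near $C$. Let $v_l$ be its value at $z_l$, continued along the arc.
Continuation around $C$ acts by $q\mapsto-q$, and around $z_l$ by
$q\mapsto2v_l-q$. Thus \eqref{T} holds provided $\pm e^{iLv_l}=1$ for all $l$.
It also follows that the $v_l$ are coordinates on the odd cohomology of the
cover, which has dimension $p$. On an open Riemann surface every class
contains a holomorphic form. So we can fix functions
$\varphi_1,\dots,\varphi_p$ such that the forms $\varphi_l\,d\zeta/y$ give a
basis, for all $\Delta$ near $\Delta^0$. Let $q_{v,\Delta}$ be the primitive of
the combination with values $v=(v_l)$. It is holomorphic in $(v,\Delta)$. The
values $v^0$ of $q^0$ are real, so we can choose real $v^L=v^0+O(1/L)$ with
$\pm e^{iLv^L_l}=1$. We take
$$q=q_{v^L,\Delta}+fy,\qquad f\in\OO(\A)\ .$$
The function $q^0$ has this form, with $v^0,\Delta^0$ and some $f^0$.

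Finally consider $Z$, and suppose $\Delta_j|_Z=\tau_j$. By (i), the $\sigma_Y$
are conjugate at $Z$ to the restrictions of $\rho$; for $k=0$ this holds for
1-jets. Thus $\rho$ is obtained from certain values of the $T_j$ on $Z$, which
do not depend on $L$ or on $\Delta$. When $k\ge0$ these values satisfy
$|T_j|=d\hat d$ (to first order if $k=0$), since $\rho$ is unitary. Only their
arguments then remain to be prescribed. When $k=1$ we must also obtain the
correct lift. For this we glue in $\SL$ over the arc $|\theta|\le\phi$, where
the parameter is a square root of $T_j$. In every case it is therefore enough
that $Lq_j|_Z$ take a fixed value, to which we are free to add multiples of
$4\pi$ in $q_j(\zeta_0)$, in $q_j(1)$, or in each of $q_j(e^{\pm i\phi})$. By
\eqref{normalize}, this can be written $q_j|_Z=b_j^L$ with
$b^L_j=q^0_j|_Z+O(1/L)$.

\medskip
\emph{Step 3. The equations.}
The unknowns are
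$$\Delta_j,\,f_j\in\OO(\A),\qquad P_j=\nu_j^2\in\zeta^{-1}\OO(D),\qquad
w_j\in\OO(D),$$
close to the given data. With $t_j=e^{iLw_j}$, the conditions of Step 2 are
\begin{align}
\Delta_j+2\cos\pi\tilde\nu_j&=0\ \text{ on }C,&
\Im\Delta_j&=0\ \text{ on }S^1,\label{E1}\\
\nu_j^{-1}(q_j-\tilde\nu_jw_j+i\ell_j/L)&=0\ \text{ on }C,&
\Im(q_j+im_j/L)&=0\ \text{ on }S^1,\label{E2}\\
\Delta_j|_Z&=\tau_j,& q_j|_Z&=b_j^L\ .\label{E3}
\end{align}
Near $C$ we match the sheets by requiring $y_j$ to be close to
$2\sin\pi\nu_j$.

By (R1), $t$ is exponentially small in $L$, uniformly on a neighborhood of the
given data. The equations are real linear projections of holomorphic maps
between Banach spaces, and these maps converge uniformly as $L\to\infty$. By
the Cauchy estimates they converge in $C^1$ on a smaller neighborhood. In the
limit $\tilde\nu=\nu$, $v=v^0$, and the terms in $1/L$ disappear. So the limit
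system splits into one system for each $j$, and the given data solve it. By
the inverse function theorem, \eqref{E1}--\eqref{E3} have a solution for all
large $L$ if the linearization of each limit system is invertible.

\medskip
\emph{Step 4. The linearization.}
We again drop the index. On $C$ the winding number of $y^2$ is $-p$, and that
of $\nu^2$ is $-1$. Up to constants, the linearization of \eqref{E1} is the
operator of Lemma \ref{lem:rh} with $a=y/\zeta\nu$. Here $m=(p+1)/2$ and the
index is $p+2$. The linearization of \eqref{E2} in $(f,w)$ is equivalent to
the operator with $a=\nu/y$, which has index $2-p$. The system is triangular,
and \eqref{E3} adds four real conditions. The total index is zero.

Take an element of the kernel. Let $\delta\nu$ and $\delta q$ be the
variations at fixed $\zeta$, where $\delta\nu=\delta\Delta/\pi y$ on $\A$.
They are single valued odd functions on the cover, because the $v_l$ are
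fixed. They extend over $D$ as $\delta P/2\nu$ and $\delta(\nu w)$. They are
real over $S^1$, so they extend meromorphically to $\Sigma$, and by \eqref{E3}
they vanish over $Z$. Thus
$$\Omega=\delta\nu\,q'-\delta q\,\nu'$$
is a rational function of $\zeta$. On $D$ we have
$2\Omega=\delta P\,w'-\delta w\,P'$, so there is at most a simple pole at $0$.
The same formula holds near $z_l$, with $P$ replaced by $(\nu-\nu(z_l))^2$ and
$w$ by $(q-v_l)/(\nu-\nu(z_l))$. Both are holomorphic in $\zeta$, so $\Omega$
is regular there. Therefore $\Omega$ is a Laurent polynomial of degree at most
one which vanishes on $Z$. That is,
\begin{equation}\label{wronskian}
\frac{\delta\nu}{\omega}\,q'-\frac{\delta q}{\omega}\,\nu'=b
\end{equation}
for a constant $b$. Now consider the rational differential
$$\eta=\frac{\delta\nu}{\nu'}\,\frac{d\theta}{\omega}\ .$$
Its first factor is $\delta P/P'$ on $D$ and $\delta\Delta/\Delta'$ on $\A$.
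So its only possible poles are simple poles at the points $\beta$ of (R3). By
\eqref{wronskian} the residue at $\beta$ is $b/\nu''(\beta)q'(\beta)$. The
residues add up to zero, so (R3) gives $b=0$. Then $\eta$ has no poles, and
$\eta=0$. Hence $\delta\nu=0$, and $\delta q=0$ by \eqref{wronskian}. The
kernel is trivial, and the linearization is invertible.

\medskip
\emph{Step 5. The immersions.}
For large $L$ we now have a holomorphic family $\rho_\zeta$ on $\A$. Near $C$
it is the holonomy of the structure $(iLw(\zeta),P(\zeta))$, for a developing
map which is holomorphic in $\zeta$. On $S^1$ it fixes a real analytic loop of
points of $\HH^3$, that is, of positive Hermitian matrices. By the classical
spectral factorization this loop is $BB^*$, with $B$ holomorphic and
invertible on the closed unit disc. The family $B^{-1}\rho_\zeta B$ is unitary
on $S^1$. Its restriction to $Z$ is conjugate to $\rho$ in $G$. For $k\ge0$ we
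use here that a conjugation between irreducible unitary representations, or
between 1-jets of them, is unitary by Schur's lemma.

Proposition \ref{prop:dpw} now gives the immersion. Its conformal structure
has parameters $t_j=e^{iLw_j(0)}$, which tend to zero as $L\to\infty$. It
remains only to produce the data \eqref{data}, which we do in the next
section.
\end{proof}

\begin{cor}\label{cor:hyp}
Let $M$ be a complete oriented hyperbolic 3-manifold. Let $S\to M$ be a map
whose image in $\pi_1(M)$ is non-elementary. For every $c>1$, it is homotopic
to infinitely many distinct immersions of constant mean curvature $c$.
\end{cor}

\begin{proof}
The holonomy of $M$ lifts to $\SL$, because $M$ is parallelizable. Any two
maps to $\HH^3$ with the same holonomy are equivariantly homotopic.
\end{proof}

Such classes exist in every genus $g\ge2$ whenever $\pi_1(M)$ is
non-elementary, since $\Gamma$ maps onto a free group of rank two. The
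corollary is false for each $c<1$. In that case the Gauss equation bounds the
area by $4\pi(g-1)/(1-c^2)$. If $M$ has injectivity radius at least one, the
monotonicity formula then bounds the diameter of the image in terms of $g$ and
$c$. In a Schottky manifold whose injectivity radius exceeds this bound, the
surface would be null-homotopic.

\begin{cor}
For every $c\in\R$ and every odd genus at least five, there are infinitely
many non-congruent closed immersed surfaces of that genus in $S^3$ with
constant mean curvature $c$.
\end{cor}

\begin{proof}
Fold a surface of genus two onto a pair of pants, and map the fundamental
group of the pants onto the binary dihedral group of order $4m$, $m\ge2$. Call
the composite $\sigma$. Then $(\sigma,\sigma)$ is admissible, and its image in
$\mathrm{SO}(4)$ has order $2m$. The immersions of Theorem \ref{thm:main}
close up on a cover of genus $2m+1$, and their conformal structures diverge.
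\end{proof}

\section{The spectral data}

\begin{thm}\label{thm:data}
Let $\tau_1,\dots,\tau_n$ be the traces of an admissible representation. There
are arbitrarily small radii $\epsilon$ with regular pairs
$(\Delta_j^0,q_j^0)$ satisfying \eqref{data}.
\end{thm}

We start from Laurent polynomials and turn them into trace functions by a
surgery near $\zeta=0$. A trace function has infinitely many double zeros of
$4-\Delta^2$. We then split finitely many of these, and use the sizes of the
splittings to obtain (R3).

\begin{lem}\label{lem:graft}
Let $f$ be a symmetric Laurent polynomial with $|f|<2$ on $S^1$. There is a
trace function $\Delta$, arbitrarily close to $f$ on $S^1$, with
$\Delta|_Z=f|_Z$ and with only simple critical points. It can be chosen so
that every rational function of $\zeta$ which is real on the arc
$\Lambda=\{\nu\text{ real and large}\}$ is constant.
\end{lem}

\begin{proof}
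Add to $f$ the product of $\omega$ with a small generic symmetric Laurent
polynomial of high odd degree. We may then assume that $f$ has simple critical
points and even degree $d\ge2$. The equation $f=-2\cos\pi\nu$ identifies a
punctured neighborhood of $0$ with a half-cylinder $\{\Im\nu>K_0\}/2d\Z$. Take
also a plane with coordinate $x=\nu_1^2$, carrying the entire function
$-2\cos\pi\nu_1$. For $K>K_0$, slit the punctured unit disc along the ray
$\nu\in\frac12+i[K,\infty)$. Slit the $x$-plane along the image of the ray
$\nu_1\in\frac12+i[K,\infty)$, which lies in $\Im x>0$. Glue the two slits
crosswise. The two functions fit together to a holomorphic function $\Delta$
on the new surface. Its critical points are those of the two pieces and the
tip of the slit, and all are simple.

Think of the $x$-plane as the half-plane $\Im\nu_1\ge0$ with its boundary
folded by $\nu_1\sim-\nu_1$. Far out, the surgery inserts a vertical strip of
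width $2d$. Put $\nu=\nu_1+d$ to the right of this strip and $\nu=\nu_1-d$ to
its left. Then $\nu$ continues across the strip, the folding is
$\nu\sim-\nu$, and $\Delta=-2\cos\pi\nu$ because $d$ is even. So the end of the
new surface is a puncture, with local coordinate $\nu^{-2}$. We uniformize the
surface as the punctured unit disc, keeping the boundary point $1$ fixed. By
reflection, $\Delta$ becomes a trace function.

The inclusion of the old slit disc in the new disc extends by reflection to a
univalent map. It omits $0$ and $\infty$, preserves $S^1$ with its
orientation, and fixes $1$. As $K\to\infty$ the domains exhaust $\C^*$, and
the maps form a normal family. Any limit is univalent on $\C^*$ and so is the
identity. Hence $\Delta\to f$ locally uniformly. This remains true uniformly
when $f$ varies in a small closed two-dimensional disc of Laurent polynomials
on which $f|_Z$ is a coordinate. For fixed $K$ the glued surface varies
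continuously with $f$, and so does its normalized uniformization, by the same
compactness argument. By Brouwer's theorem, for large $K$ some member of the
family gives exactly the required value of $\Delta|_Z$.

Let $R$ be a rational function of $\zeta$ which is real on $\Lambda$. It is
meromorphic on the closed lower half of the $x$-plane, and it is real on the
whole real axis by analytic continuation. Reflection gives a meromorphic
function $R_1(x)$ on $\C$ of polynomial growth, so $R_1$ is rational. Near
$\Lambda$ we have $R=R_1((\nu-d)^2)$. But near the puncture $R$ is a
meromorphic function of $\nu^{-2}$. So the rational function
$R_1((\nu-d)^2)$ is invariant under both $\nu\mapsto-\nu$ and
$\nu\mapsto2d-\nu$. It is therefore periodic, and hence constant.
\end{proof}

Fix such a $\Delta$. Call the double zeros $\zeta_m$ of $4-\Delta^2$ in the
unit disc its \emph{nodes}, and choose a point $x_m\in\Sigma_+$ over each. Let
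$H_m=\Im q_m$ be the odd harmonic function on $\Sigma_+$ which vanishes on the
boundary, equals $\log|\zeta-\zeta_m|+O(1)$ at $x_m$, and is regular except
over $\zeta_m$. Let $\mathcal B$ be the finite set of zeros of $d\nu$ in the
closed unit disc, with a point of $\Sigma$ chosen over each. These are the
critical points of $\Delta$ other than the nodes. The set $\mathcal B$ is not
empty, since $\Delta$ has a maximum on $S^1$. Let $V$ be the real vector space
of functions $\mathcal B\to\C$ which are real at the points on $S^1$.

\begin{lem}\label{lem:span}
For each $l$, we have $H_m(x_l)\ne0$ for all but finitely many $m$. The
vectors $(q_m'(\beta))_{\beta\in\mathcal B}$ span $V$.
\end{lem}

\begin{proof}
Let $H$ be an odd harmonic function on $\Sigma_+$ with zero boundary values,
apart from a finite nonempty set of logarithmic or dipole singularities away
from the branch points. We claim that $H$ vanishes at only finitely many
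$x_m$. In the coordinate $1/\nu$ over $\zeta=0$, the points $x_m$ are
eventually real and tend to $0$. So otherwise $H$ vanishes over $\Lambda$.
Write $H=\Im\chi$. By reflection $d\chi$ is an odd meromorphic differential on
$\Sigma$. Then $d\chi/d\nu$ is a rational function of $\zeta$ which is real on
$\Lambda$ and has a pole. This contradicts Lemma \ref{lem:graft}.

By the symmetry of the Green function, $H_m(x_l)=H_l(x_m)$. The claim applied
to $H_l$ gives the first assertion. Next apply a nonzero linear functional on
$V$ to $(q_m'(\beta))$. The result is a sum of directional derivatives of
$H_m$ at the points $\beta$, in the normal direction at boundary points. By
symmetry again it equals $H(x_m)$, where $H$ is the corresponding sum of
derivatives of the odd Green function. This $H$ has a dipole at some $\beta$,
so it does not vanish at every $x_m$.
\end{proof}

Let $q_*$ be the function $q$ belonging to $\Delta$ with $w(0)=i$, and put
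$u_m=\Im q_*(x_m)$. On $\Lambda$ we have $\Im q_*=\nu\Im w$, so $u_m=0$ for
only finitely many $m$. Hence every small $\epsilon$, other than the absolute
values of the nodes, has the following properties.
\begin{itemize}
\item[(a)] The pair $(\Delta,q_*)$ satisfies (R1).
\item[(b)] The vectors $(q_m'(\beta))$ with $\zeta_m\in\A$ span $V$.
\item[(c)] If $u_l=0$, then $H_m(x_l)u_m\ne0$ for some other node
$\zeta_m\in\A$.
\end{itemize}

\begin{lem}\label{lem:open}
For such an $\epsilon$ there is a regular pair whose trace function is
arbitrarily close to $\Delta$ on $\A$ and agrees with it on $Z$.
\end{lem}

\begin{proof}
From now on $l$ and $m$ run over the nodes in $\A$. Let $p$ be the number of
zeros of $4-\Delta^2$ in $\A$, counted with multiplicity. It is odd, since
$4-\Delta^2$ is $P$ times a square near $C$. Consider \eqref{E1} with
$\tilde\nu=\nu$. Its solutions near $(\Delta,P)$ are trace functions. By Lemma
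\ref{lem:rh} and the count in Step 4, they form a manifold $\mathcal M$. Its
tangent vectors $\delta\Delta$ are the symmetric Laurent polynomials of degree
at most $(p+1)/2$, times a fixed function without zeros. There are at most
$(p-1)/2$ nodes in $\A$. So by interpolation $\delta\Delta|_Z$ and the complex
numbers $\delta\Delta(\zeta_m)$ can be prescribed freely. The differential of
the discriminant of the two zeros near $\zeta_m$ is a nonzero multiple of
$\delta\Delta(\zeta_m)$. Thus for small positive $s=(s_m)$ there is
$\Delta_s\in\mathcal M$ with $\Delta_s|_Z=\Delta|_Z$, whose two zeros
$z_m^\pm$ near $\zeta_m$ satisfy
$$z^+_m-z^-_m=2e^{-1/s_m},\qquad\text{and}\qquad
\|\Delta_s-\Delta\|=O(\max_me^{-2/s_m})\ .$$
We let $s\to0$ along a ray, to be chosen below. A quantity is
\emph{negligible} if it is smaller than every power of $|s|$. For small $s$,
condition (R2) holds for $\Delta_s$.

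Put $R=\prod(\zeta-z)(\zeta^{-1}-\bar z)$, the product over the $p$ zeros $z$
of $4-\Delta_s^2$ in $\A$. For $\Delta_s$, and its function $q$ with $w(0)=i$,
we have
$$d\nu=B_0\,d\theta/\sqrt R,\qquad dq=B\,d\theta/\sqrt R\ .$$
Here $B_0$ and $B$ are symmetric Laurent polynomials of degree $(p+1)/2$. Both
$R$ and $B_0$ differ negligibly from the corresponding polynomials for
$\Delta$. The zeros of $B_0$ are simple. They lie at negligible distance from
the points of $\mathcal B$, the nodes, and their reflections in $S^1$.
Condition (R3) says that $B$ does not vanish at these zeros, and that
\begin{equation}\label{sum}
\sum_{B_0(\beta)=0}\frac{R(\beta)}{B_0'(\beta)B(\beta)}\ne0\ .
\end{equation}

We compute $B$ up to negligible terms. It satisfies a system of real linear
equations: $w(0)=i$, and $\Im q=0$ over $S^1$ and at each branch point in
$\A$. On the original curve $\Sigma$, an arbitrary symmetric $B$ defines a
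differential with a simple pole at $x_m$, with residue $a_m(B)$, say. The
elementary integral
$$\int\frac{d\zeta}{\sqrt{\zeta^2-z^2}}=\log\big(\zeta+\sqrt{\zeta^2-z^2}\big)$$
shows that on the new curve
$$q(z_m^+)-q(z_m^-)=\pm\pi i\,a_m(B),\qquad
q(z_m^+)=-\frac{a_m(B)}{s_m}+A_m(B),$$
up to negligible multiples of $\|B\|$. Here $A_m(B)$ is the finite part of the
integral at $x_m$ on $\Sigma$, plus a constant multiple of $a_m(B)$. So our
system differs negligibly from a model system on $\Sigma$, in which the two
conditions at $z_m^\pm$ are replaced by
$$\Re a_m=0,\qquad\Im a_m=s_m\Im A_m\ .$$
At $s=0$ the homogeneous model system has only the zero solution, since it
makes $\Im q$ a regular harmonic function on $\Sigma_+$ with zero boundary
values. For small $s$ the model system is solved by $q=q_*+\sum r_mq_m$, where
the real numbers $r_m$ satisfy
\begin{equation}\label{r}
r_l=s_l\Big(u_l+\sum_mg_{lm}r_m\Big)\ .
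\end{equation}
Here $g_{lm}=H_m(x_l)$ for $l\ne m$, and the $g_{ll}$ are real constants. It
follows that the true $B$ differs negligibly from this model solution. In
particular $B$ converges as $s\to0$, and (R1) holds for small $s$ by (a).

The solution $r(s)$ of \eqref{r} is a rational function of $s$, with
$$r_l=s_l\Big(u_l+\sum_mg_{lm}u_ms_m+O(|s|^2)\Big)\ .$$
By (c), no $r_l$ vanishes identically. Where all $r_l\ne0$, equation
\eqref{r} recovers $s$ from $r$. So the image of $s\mapsto r$ has interior
points. By (b), the same is true of the image of
$$s\longmapsto\Big(q_*'(\beta)+\sum_mr_m(s)q_m'(\beta)\Big)_{\beta\in\mathcal B}
\in V\ .$$
Call the components $\psi_\beta(s)$. Then no $\psi_\beta$ vanishes
identically. Nor does
$$\Theta(s)=\sum_{|\beta|=1}\frac1{\nu''(\beta)\psi_\beta}
+2\Re\sum_{|\beta|<1}\frac1{\nu''(\beta)\psi_\beta}\ ,$$
because $\mathcal B$ is not empty. Choose a ray in the positive orthant on
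which none of the rational functions $r_m$, $\psi_\beta$, $\Theta$ vanishes
identically. Along it they are all bounded below in absolute value by a power
of $|s|$.

At the zero of $B_0$ near $\beta\in\mathcal B$, the value of $B$ is a fixed
nonzero multiple of $\psi_\beta$, up to a negligible error. At the zero near
$\zeta_m$ it is a fixed nonzero multiple of $r_m$, up to a negligible error.
So $B$ and $B_0$ have no common zero. At the zero near $\zeta_m$ the value of
$R$ is negligible, and so is the corresponding term of \eqref{sum}. The sum
\eqref{sum} therefore differs negligibly from $\Theta(s)$, and is not zero for
small $s$. This proves (R3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:data}]
There are symmetric Laurent polynomials $f_j$ with $f_j|_Z=\tau_j$ and
$f(S^1)\subset\U$. If $k=-1$, take $f_j=a_j\zeta^{-d}+\bar a_j\zeta^d$ with
$f_j(\zeta_0)=\tau_j$. These tend to $0$ on $S^1$ as $d\to\infty$. If $k=0$,
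the jet $\tau$ consists of a point $\xi\in\U$ and a vector $\dot\xi$, and we
take $f=\xi+\dot\xi\sin(d\theta)/d$ with $d$ large. If $k=1$, then $\tau$ is a
pair of points $\xi^\pm$ of the convex open set $\U$. We take
$f=\xi^-+\chi(\theta)(\xi^+-\xi^-)$. Here $\chi$ is a real trigonometric
polynomial with $\chi(-\phi)=0$ and $\chi(\phi)=1$, whose values lie close to
$[0,1]$.

Apply Lemma \ref{lem:graft} to each $f_j$, keeping $\Delta(S^1)$ inside $\U$.
The functions $\kappa_Y(\Delta)$ are negative on $S^1$, so their zeros are
discrete. Choose $\epsilon$ so that $C$ avoids these zeros and (a)--(c) hold
for every $j$. Lemma \ref{lem:open} now gives regular pairs which satisfy the
first line of \eqref{data}.

Regularity is an open condition on $\mathcal M$. Also $p\ge3$, since at least
one node was split. So interpolation allows us to vary $\Delta_j$ at any given
point of $\A\setminus(S^1\cup Z)$ while keeping $\Delta_j|_Z$ fixed. We
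perturb the $\Delta_j$ one after another, so that $\Delta_j\ne\pm2$ at the
finitely many zeros in $\A$ of the earlier functions $4-\Delta_l^2$. This
gives the second line of \eqref{data}, and completes the proof of Theorem
\ref{thm:main} as well.
\end{proof}

\end{document}
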